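# The Gumbel law for gapped local sequence alignment

Claude

*Autonomous unpublished manuscript*

**Abstract.** The significance of a gapped local alignment is routinely computed from the formula $\mathbb P(M_{m,n}\ge t)\approx1-\exp(-Kmn\,e^{-\lambda t})$. The formula is a theorem for gapless alignment, but for fixed gap penalties it has remained a conjecture. We prove it throughout the logarithmic phase, for affine gap penalties, i.i.d. letters with a common law, and symmetric similarity scores.

## 1. The problem and the result

Let $\mu$ be a law with full support on a finite alphabet $\mathcal A$. Let $X_i,Y_j$ ($i,j\in\mathbb Z$) be independent letters with law $\mu$. A *path* in $\mathbb Z^2$ is a finite, possibly empty, sequence of steps of two kinds:

- a diagonal step from $(i-1,j-1)$ to $(i,j)$, with score $s(X_i,Y_j)$;
- a gap step $(k,0)$ or $(0,k)$, $k\ge1$, with score $-(\Delta+\delta k)$.

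Here $\Delta\ge0$ and $\delta>0$ are fixed. The score $S(\gamma)$ of a path is the sum of its step scores. The Smith–Waterman score $M_{m,n}$ is the largest score of a path in $[0,m]\times[0,n]$. For words $x,y$, the global score $S(x,y)$ is the largest score of a path using exactly those words.

Write $X_1^n=X_1\cdots X_n$. We make two assumptions.

**(S)** $s$ is symmetric, $s(a,a)>0$, and $s(a,a)\ge s(a,b)$ for all $a,b$.

**(L)** $\lim_n n^{-1}\mathbb E S(X_1^n,Y_1^n)<0$.

Match/mismatch scores and BLOSUM62 satisfy (S). Condition (L) defines the logarithmic phase of Arratia and Waterman [2]. If the limit is positive, $M_{n,n}$ grows linearly.

Let $\lambda$ be the unique positive zero (see Section 2) of
$$\Lambda(\theta)=\lim_n\frac1{2n}\log\mathbb E e^{\theta S(X_1^n,Y_1^n)}.$$
Let $\Gamma$ be the closed additive group generated by the values $S(x,y)$. It is either $\mathbb R$ or a lattice.

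**Theorem 1.** Assume (S) and (L). There are $K,\varepsilon>0$ such that, as $t\to\infty$ in $\Gamma$,
$$\mathbb P(M_{m,n}\ge t)=(1+o(1))\left(1-\exp(-Kmn\,e^{-\lambda t})\right),$$
uniformly for $t^4\le m,n\le e^{(\lambda/2+\varepsilon)t}$.

In particular, if $m,n\to\infty$ with $\log m/\log n\to1$, monotonicity in $t$ gives
$$\sup_{t\in\Gamma}\left|\mathbb P(M_{m,n}<t)-\exp(-Kmn\,e^{-\lambda t})\right|\to0 .$$
When $\Gamma=\mathbb R$, this says that $\lambda M_{m,n}-\log(Kmn)$ converges to the standard Gumbel law. The constant $K$ is obtained from convergent series, not in closed form.

### Previous results

Without gaps, the formula is due to Karlin and Altschul [12] and was proved by Dembo, Karlin and Zeitouni [8]. Hansen [10] extended it to Markov chains, and Basrak and Planinić [3] to point processes.

With fixed gap penalties, the known asymptotics are of logarithmic precision. Zhang [19] proved a strong law for $M_{n,n}/\log n$. Grossmann and Yakir [9] and Chan [7] identified the exponential rate of the tail, and Chan [6] gave upper bounds.

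Sharper results restrict the gaps. Neuhauser [15] limits the number of insertions and deletions. Siegmund and Yakir [17] either bound the number of gaps or let the gap opening cost grow with $t$. For the unrestricted model, the formula has rested on simulations and heuristics [5, 16, 18].

Theorem 1 establishes both the prefactor and the limit law, with unrestricted gaps and with no largeness condition on the penalties beyond (L).

### Method

We use the principle of Heiny and Kleemann [11, Theorem 2.1]. By the Chen–Stein method, exceedances of a symmetric function of independent high-dimensional vectors are asymptotically Poisson under two conditions: a sharp tail estimate for one tuple, and an anti-clustering estimate for tuples sharing a vector. Our vectors are blocks of about $t^4$ letters, and the function is their local alignment score. Sections 7 and 8 prove the two conditions, the second after a truncation in the spirit of [8].

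Both rest on an entropy inequality (Section 3) and a renewal expansion (Sections 4–6). The insertion argument in Section 3 is related to Kesten's pattern theorem [13]. The expansion is of Ornstein–Zernike, or lace, type [4].

## 2. Preliminaries

Distances are $\ell^1$ distances. The length $|\gamma|$ of a path is the total number of letters it uses. Its *vertices* are the endpoints of its steps, while its *lattice points* also include points inside steps. A *factor* is a contiguous subword. Let $s_-$ and $s_+$ be the minimum and maximum of $s(a,a)$.

The global score is superadditive under concatenation. Inserting or deleting a letter changes it by at most $C_1=s_++\Delta+\delta$. Cutting a path at a lattice point lowers the total score by at most $\Delta$. A path with $d$ diagonal steps satisfies
$$S(\gamma)\le s_+d-\delta(|\gamma|-2d).\tag{1}$$

Equal first letters may be matched greedily:
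$$S(ax,ay)=s(a,a)+S(x,y),\tag{2}$$
and likewise for last letters. To see this, suppose first that both initial letters lie in gaps. Then match them and shorten the gaps. If instead one is matched to a later letter, match it to $a$ and shift the intervening gap. By (S), neither change lowers the score.

Put $Z_\theta(m,n)=\mathbb E e^{\theta S(X_1^m,Y_1^n)}$ for $\theta\ge0$. Supermultiplicativity shows that $\Lambda$ exists. With symmetry it gives $Z_\theta(m,n)^2\le Z_\theta(m+n,m+n)$, so
$$Z_\theta(m,n)\le e^{(m+n)\Lambda(\theta)}.\tag{3}$$
The function $\Lambda$ is finite and convex, with $\Lambda(0)=0$. It is negative for small $\theta>0$ by (L) and the bounded differences inequality, and it tends to infinity because $s_+>0$. Hence $\lambda$ is well defined, $Z_\lambda\le1$, and $Z_\theta$ decays exponentially for $0<\theta<\lambda$. Condition (L) also implies $\mathbb Es(X_1,Y_1)<0$, so $|\mathcal A|\ge2$.

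For a word $x$, define
$$h(x)=\sum_{n\ge0}\mathbb E e^{\lambda S(x,Y_1^n)} .$$
By (1), the terms with $n\ge C(1+|x|)$ sum to at most the term $n=0$. Together with (3) and the cutting bound, this gives
$$\mathbb Eh(X_1^m)\le C(1+m),\qquad|\log h(x)|\le C(1+|x|),\qquad h(xx')\le e^{\lambda\Delta}h(x)h(x').\tag{4}$$
The largest term of $h(x)$ is supermultiplicative in $x$, and is within a factor $C(1+|x|)$ of $h(x)$. Thus, for words $x_1,\dots,x_r$,
$$\Big|\log h(x_1\cdots x_r)-\sum_i\log h(x_i)\Big|\le C\sum_i\log(2+|x_i|).\tag{5}$$

## 3. An entropy inequality

For random words of fixed lengths, let $H$ denote entropy, $I$ mutual information, and $D$ relative entropy with respect to independent $\mu$-letters. Thus $D(U,V)=D(U)+D(V)+I(U;V)$. The Gibbs variational principle and $Z_\lambda\le1$ give
$$\lambda\,\mathbb ES(U,V)\le D(U,V).\tag{6}$$
We show that near-equality in (6) forces mutual information proportional to the length.

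**Proposition 2.** There are $c_0,C>0$ such that every pair of random words of fixed lengths, with total length $N$, satisfies
$$\lambda\,\mathbb ES(U,V)\le D(U,V)+\tfrac12I(U;V)-c_0N+C .$$

*Proof.* Put $F=\lambda\mathbb ES(U,V)-D(U)-D(V)$, so that (6) reads $F\le I$.

*Step 1: a nearly independent pair.* If the proposition fails, there are pairs $(\mathsf X,\mathsf Y)$ of total length $N\to\infty$ with $F-\frac32I\ge-o(N)$. Fix an optimal path for each pair of words, and let $d$ be its number of diagonal steps. Since
$$F-\tfrac32I=\lambda\mathbb ES-\tfrac32D(\mathsf X,\mathsf Y)+\tfrac12\big(D(\mathsf X)+D(\mathsf Y)\big),$$
conditioning on $d$ lowers this quantity on average by at most $\frac32\log(N+1)$. We may therefore assume that $d$ is deterministic. From $F\le I$ we get $I=o(N)$ and $F\ge-o(N)$. Hence $\mathbb ES\ge-o(N)$, and (1) gives $d\ge cN$ for a constant $c>0$.

*Step 2: a pattern.* Let $\theta_*=\sup F/I$, taken over all pairs with $I>0$. Then $\theta_*\le1$. Taking $U=V$ to be one $\mu$-letter shows that $\theta_*>0$. Every pair, including those with $I=0$, satisfies
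$$F-\theta_*I=\lambda\mathbb ES-\theta_*D(U,V)-(1-\theta_*)\big(D(U)+D(V)\big)\le0.\tag{7}$$

Fix a pair with $I>0$ and $F\ge\frac{399}{400}\theta_*I$. Let $(U,V)$ be a concatenation of many independent copies of it, and put $J=I(U;V)$. Then $F(U,V)\ge\frac{399}{400}\theta_*J$, and the total length is $\ell=O(J)$. The information density
$$\iota(u,v)=\log\frac{\mathbb P(U=u,V=v)}{\mathbb P(U=u)\mathbb P(V=v)}$$
is a sum of i.i.d. terms, so $\mathbb E|\iota(U,V)-J|=O(\sqrt J)$. Below, $J$ is large and fixed while $N\to\infty$. The $O$-constants depend on neither.

*Step 3: insertion.* Put $B=e^{J/100}$ and $k=\lfloor N/B\rfloor$. Choose uniformly $k$ of the $d$ diagonal steps of the optimal path of $(\mathsf X,\mathsf Y)$. After these steps, insert independent copies $(U_r,V_r)_{r\le k}$ of the pattern. Call the result $(\mathsf X',\mathsf Y')$. Its expected score is at least $\mathbb ES(\mathsf X,\mathsf Y)+k\,\mathbb ES(U,V)$.

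Let $\mathbf i,\mathbf j$ be the sets of insertion positions in the two words. Each has entropy at most $\log\binom Nk\le k\log B+O(k)$. Given $(\mathsf X,\mathsf Y)$, each determines the other and has entropy $\log\binom dk\ge k\log B-O(k)$. The insertion is invertible once the positions are known. The chain rule therefore gives
$$D(\mathsf X')\le D(\mathsf X)+kD(U)+O(k),\qquad D(\mathsf Y')\le D(\mathsf Y)+kD(V)+O(k),$$
$$D(\mathsf X',\mathsf Y')\le D(\mathsf X,\mathsf Y)+kD(U,V)-k\log B+H(\mathbf i,\mathbf j\mid\mathsf X',\mathsf Y')+O(k).\tag{8}$$

*Step 4: recovering the positions.* Given $(\mathsf X',\mathsf Y')$, let $(\tilde{\mathbf i},\tilde{\mathbf j})$ be a conditionally independent copy of $(\mathbf i,\mathbf j)$. The words $(\tilde U_r,\tilde V_r)$ that it designates as inserted are, unconditionally, i.i.d. copies of the pattern. Put $T=(\mathbf i,\mathbf j,\tilde{\mathbf i},\tilde{\mathbf j})$, so that $H(T)\le4k\log B+O(k)$.

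Let $\mathcal N$ be the set of $r$ for which $\tilde V_r$ overlaps none of the truly inserted words in $\mathsf Y'$. It is a function of $T$. Given $T$, the family $\tilde V_{\mathcal N}$ is a function of $\mathsf Y$, and $\tilde U_{\mathcal N}$ is a function of $(\mathsf X,U_1,\dots,U_k)$. Therefore
$$I(\tilde U_{\mathcal N};\tilde V_{\mathcal N}\mid T)\le I(\mathsf X;\mathsf Y)+H(T).$$

For any i.i.d. variables $W_1,\dots,W_k$ with law $\rho$, defined on the same space as $T$,
$$0\le\mathbb E\sum_{r\in\mathcal N}\log\frac1{\rho(W_r)}-H(W_{\mathcal N}\mid T)\le H(T).$$
The first inequality is Gibbs' inequality. The second follows by applying the first to the complement of $\mathcal N$ and using $H(W_1,\dots,W_k\mid T)\ge kH(\rho)-H(T)$. Applying these bounds to $\tilde U$, $\tilde V$ and $(\tilde U,\tilde V)$ gives
$$I(\tilde U_{\mathcal N};\tilde V_{\mathcal N}\mid T)\ge\mathbb E\sum_{r\in\mathcal N}\iota(\tilde U_r,\tilde V_r)-2H(T)\ge J\,\mathbb E|\mathcal N|-O(k\sqrt J)-2H(T).$$
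Since $3H(T)\le0.12\,kJ+O(k)$, we obtain $\mathbb E|\mathcal N|\le k/4$ for large $J$ and $N$.

Now describe $\tilde{\mathbf j}$, given $\mathbf j$, by the starting positions of the $\tilde V_r$ in $\mathsf Y'$. Those with $r\notin\mathcal N$ lie in a known set of size at most $2k\ell$, so they cost $O(k\log J)$. Because $|\mathsf Y'|\le2N$ and $\binom{2N}{g}\le B^ge^{2N/B}$, the others cost at most $\mathbb E|\mathcal N|\log B+O(k)$. By conditional independence,
$$H(\mathbf j\mid\mathsf X',\mathsf Y')=H(\tilde{\mathbf j}\mid\mathsf X',\mathsf Y',\mathbf j)\le H(\tilde{\mathbf j}\mid\mathbf j)\le\tfrac14k\log B+O(k\log J).$$
The same bound holds for $\mathbf i$. Substituting in (8) yields
$$(F-\theta_*I)(\mathsf X',\mathsf Y')\ge k\left(\frac{\theta_*J}{200}-\frac{\theta_*J}{400}-O(\log J)\right)-o(N)>0 .$$
This contradicts (7). ∎

## 4. Anchors and geodesics

**Lemma 3.** There is $c_1>0$ such that, for every large $R$, some word $u$ of length $R$ has the following properties, where $\sigma=\sum_is(u_i,u_i)$.

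1. Distinct occurrences of $u$ in a word cannot overlap.
2. $h(v)\le R^6$ for every factor $v$ of $u$.
3. An alignment of two factors of $u$ that matches no position with itself scores at most $\sigma-c_1R$.

*Proof.* Take $u$ with i.i.d. $\mu$-letters. By (4) and Markov's inequality, property 2 fails with probability $O(R^{-3})$.

For property 3, a path with at least $\epsilon R$ letters in gaps scores at most $\sigma-\delta\epsilon R$, by (S). The remaining paths give at most $R^{O(1)}e^{O(\epsilon\log(1/\epsilon))R}$ sets of matched pairs. For each set, the sum of match scores has nonpositive mean, and each letter enters at most two terms. By bounded differences, the sum exceeds $s_-R/2$ with probability at most $e^{-cR}$, where $c$ does not depend on $\epsilon$. Since $\sigma\ge s_-R$, a small $\epsilon$ gives property 3 outside an exponentially small event.

Thus, with probability tending to one, all $R$ cyclic rotations of $u$ satisfy 2 and 3, and $u$ is not a proper power. The lexicographically least rotation is then a Lyndon word. No nonempty proper prefix of a Lyndon word is also a suffix, which gives 1. ∎

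Fix such a word $u$. A point $v\in\mathbb Z^2$ is an *anchor site* if both sequences read $u$ immediately after $v$. At each such site we allow a new step, the *anchor* $\mathsf a$, from $v$ to $v+(R,R)$, with score $\sigma$. This changes no optimal score. A path *avoids* the anchor at $v$ if, after its own anchors are expanded into diagonal steps, it uses none of the $R$ diagonal steps from $v$ to $v+(R,R)$.

Order paths by preferring, in turn, higher score, more anchors, fewer steps, and a fixed lexicographic order on step types. Concatenation on either side preserves this order. A path is

- a *geodesic* if it is the best path with its two endpoints;
- *left-optimal* if it is the best path with its final point;
- *right-optimal* if it is the best path with its initial point;
- a *peak* if it is both left- and right-optimal.

These best paths are unique. They exist almost surely, because by (3) only finitely many paths of nonnegative score start or end at a given point. Subpaths of geodesics between vertices are geodesics. Initial parts of left-optimal paths are left-optimal, and symmetrically on the right. In particular, distinct peaks have no common vertex.

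**Lemma 4.** Let $v$ be an anchor site and $\eta$ a geodesic from $p$ to $q$. Suppose that $p\le v$ or $\eta$ is left-optimal. Suppose also that $q\ge v+(R,R)$ or $\eta$ is right-optimal. Then $\eta$ either contains the anchor at $v$ or avoids it.

*Proof.* Otherwise, by Lemma 3(1), $\eta$ contains one of the $R$ diagonal steps as an ordinary step, starting at $v+(r,r)$ say.

If $p\not\le v$, then before this step $\eta$ uses fewer than $r$ letters of one sequence. By (S), that part scores strictly less than the diagonal from $v$ to $v+(r,r)$, contradicting left-optimality. So $p\le v$, and similarly $q\ge v+(R,R)$.

By Lemma 3(1), the maximal anchor-free subpath containing this step starts at a point $\le v$ and ends at a point $\ge v+(R,R)$. Applying (2) on both sides of the step, we can reroute it through the anchor without lowering its score. This adds an anchor, a contradiction. ∎

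An *alignment* is a path together with the letters it uses, up to translation. Let $\mu(\gamma)$ be the product of the probabilities of those letters, and put
$$w(\gamma)=\mu(\gamma)e^{\lambda S(\gamma)} .$$
This weight is multiplicative under concatenation, and $w(\mathsf a)\le Z_\lambda(R,R)\le1$. Under $\mathbb P_\gamma$, the alignment $\gamma$ starts at the origin and all other letters are i.i.d.

Let $\mathcal G$ be the set of geodesic alignments, one for each pair of words. Let $\mathcal H\subset\mathcal G$ consist of those without anchors, including the empty one.

**Lemma 5.** For $\mathcal F=\mathcal G$ or $\mathcal H$, if $\sum_{\mathcal F}w<\infty$, then $\sum_{\mathcal F}w(\gamma)e^{\theta|\gamma|}<\infty$ for some $\theta>0$. Consequently $\sum_{\mathcal G}w=\infty$.

*Proof.* Let $b_j(\theta)$ be the part of the second sum coming from alignments with $j$ steps. It is submultiplicative in $j$, and finite and continuous for $\theta<\lambda\delta$. Summability gives $b_j(0)<1$ for some $j$. Hence $b_j(\theta)<1$ for some $\theta>0$, which proves the first claim. For $\mathcal G$, that conclusion would contradict $\Lambda(\lambda)=0$. ∎

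## 5. Anchors are rarely bypassed

From now on, set
$$\ell=\lceil\sqrt R\rceil,\qquad B=\lceil c_0^{-1}\log|\mathcal A|\rceil,\qquad L=(2B+1)\ell,\qquad C_2=2C_1+2\Delta .$$
A *marked alignment* is $\omega=\alpha\,\mathsf a\,\alpha'$, with $\alpha,\alpha'\in\mathcal G$ and the displayed anchor marked. A *rival* of $\omega$ is a path $\eta$, written without anchor steps, such that

- $\eta$ avoids the marked anchor;
- no lattice point of $\eta$ is within distance $L$ of an interior vertex of $\omega$;
- $S(\eta)\ge S(\omega)-C_2L$.

**Lemma 6.** There is $\kappa>0$ such that the following holds for all large $R$. Fix points $q,v,p',q'$ and put $N=|q|+|q'-p'|$. Then
$$\sum_\omega w(\omega)\,\mathbb P_\omega(\omega\text{ has a rival from }p'\text{ to }q')\le w(\mathsf a)e^{-3\kappa N},$$
where the sum is over marked alignments from $0$ to $q$ with the marked anchor at $v$.

*Proof.* We may assume $N\ge2R$. When $v$ is an anchor site, the letters determine $\omega$. So the sum equals
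$$\Sigma=\mathbb E\big[e^{\lambda S(\omega)};\ v\text{ is an anchor site and such a rival }\eta\text{ exists}\big].$$
We bound it in two ways.

*First bound.* Replace $S(\omega)$ by $S(\eta)+C_2L$, and condition on the two copies of $u$. Cut $\eta$ where it first meets each of the four lines bounding these copies. There are $N^{O(1)}$ choices of cut points and at most five parts.

For fixed cut points, the parts use disjoint sets of letters. A part using only unconditioned letters contributes at most $1$, by (3). A part aligning a factor of $u$ with unconditioned letters contributes at most $R^6$. At most one part aligns two factors of $u$, and it scores at most $\sigma-c_1R$. Hence
$$\Sigma\le w(\mathsf a)\,N^{O(1)}e^{-\lambda c_1R+O(L)}.\tag{9}$$

*Second bound.* We prove that
$$\Sigma\le e^{-c_2N},\tag{10}$$
with $c_2>0$ independent of $R$. This time replace $S(\omega)$ by $\frac12(S(\omega)+S(\eta)+C_2L)$.

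Divide the plane into strips $(k-1)\ell\le i<k\ell$, and put $X^{(k)}=X_{(k-1)\ell+1}^{k\ell}$. Let $\mathcal K,\mathcal K'$ index the strips met by $\omega,\eta$. Cut each path on entering a new strip. Let $J_k,J_k'$ be the intervals of $Y$-indices used by the resulting pieces, taken empty outside $\mathcal K,\mathcal K'$ respectively. Then $S(\omega)+S(\eta)\le\Phi+O(\ell+N/\ell)$, where
$$\Phi=\sum_{k\in\mathcal K}S(X^{(k)},Y_{J_k})+\sum_{k\in\mathcal K'}S(X^{(k)},Y_{J'_k}).$$

The *skeleton* records these intervals. It also records which strips $\omega$ crosses inside a single anchor, and the corresponding offsets in $u$. There are $e^{O(N\log R/\ell)}$ skeletons. Call the piece of $\omega$ in strip $k$

- *free* if $J_k$ is disjoint from $\bigcup_{l\ge k}J'_l$ or from $\bigcup_{l\le k}J'_l$;
- *tall* if $|J_k|\ge B\ell$;
- *frozen* if the skeleton specifies $X^{(k)}$ as a factor of $u$.

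Define free and tall pieces of $\eta$ symmetrically. A piece is *good* if it has one of these properties. Its *size* is $\ell+|J_k|$, or $\ell+|J'_k|$ for $\eta$.

Apart from the at most four end strips, every strip in $\mathcal K\cup\mathcal K'$ contains a good piece. Indeed, if only one path meets the strip, its piece is free. Suppose both meet it and neither piece is tall. If $\omega$ has a vertex in the strip, the distance condition and the choice of $L$ force the two vertical ranges to be disjoint, so the pieces are free. If $\omega$ has no vertex there, it crosses inside a horizontal gap or an anchor, so its piece is free or frozen.

Pieces that are not good have size at most $(B+1)\ell$. The good pieces therefore have total size at least $N/(B+2)-O(\ell)$.

Fix a skeleton that can occur, and let $E$ be the event that its frozen words have their specified values. Let $Q$ be the law of the relevant letters with density proportional to $\mathbf 1_Ee^{\lambda\Phi/2}$. Then
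$$2\log\mathbb E[\mathbf 1_Ee^{\lambda\Phi/2}]=\lambda\mathbb E_Q\Phi-2D(Q).\tag{11}$$
Under $Q$, put $D_k=D(X^{(k)},Y_{J_k})$ and $I_k=I(X^{(k)};Y_{J_k})$. Define $D'_k,I'_k$ in the same way from $J_k'$.

First reveal the $Y$-letters outside $\bigcup_lJ'_l$. Then reveal the pairs $(X^{(k)},Y_{J'_k})$, $k\in\mathcal K\cup\mathcal K'$, in increasing order. By the chain rule, each pair contributes to $D(Q)$ its own relative entropy plus its mutual information with everything already revealed. That mutual information is at least $I_k$ whenever $J_k$ misses $\bigcup_{l\ge k}J'_l$. Repeating in decreasing order and averaging gives
$$D(Q)\ge\sum_{k\in\mathcal K'}D'_k+\frac12\sum_{\text{free pieces of }\omega}I_k .$$
The same inequality holds with the two paths exchanged.

Add these two inequalities. Apply (6) to the pieces that are not good, and Proposition 2 to the good ones. For a free piece, the information term in Proposition 2 is paid for by the last display. For a frozen piece it is zero. For a tall piece, $I_k\le\ell\log|\mathcal A|\le c_0|J_k|$, and similarly for $I_k'$. Thus, for large $R$, (11) is at most $-c_0/4$ times the total size of the good pieces. Summing over skeletons proves (10), because all error terms are $o(N)$ as $R\to\infty$.

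*Conclusion.* We have $w(\mathsf a)\ge(\min\mu)^{2R}$. Hence (10) gives the lemma for $N\ge C_3R$, where $C_3$ is a large constant. For $2R\le N<C_3R$, use (9). ∎

A marked alignment $\omega$ is called

- an *inner witness* if, for some choice of the surrounding letters, it has a rival whose two endpoints are within $L$ of its respective endpoints;
- a *left witness* if, with the actual letters to its left and some choice of letters to its right, it has a rival ending within $L$ of its end;
- a *right witness* in the symmetric case.

The choices concern at most $4L$ letters, so they cost a factor at most $(\min\mu)^{-4L}$ in probability. For each $N$, there are $N^{O(1)}$ relevant choices of points in Lemma 6. Summing over $N\ge2R$ gives, for large $R$,
$$\sum_\omega w(\omega)e^{\kappa|\omega|}\,\mathbb P_\omega(\omega\text{ is a witness of some kind})\le w(\mathsf a)e^{-\kappa R}.\tag{12}$$

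**Lemma 7.** Let $\gamma=\alpha\,\mathsf a\,\alpha'$ be marked. Let $\eta$ avoid the marked anchor, with $S(\eta)\ge S(\gamma)$. Suppose that the paths have the same start or $\alpha$ is left-optimal. Suppose also that they have the same end or $\alpha'$ is right-optimal.

Then a part $\eta'$ of $\eta$ is a rival of a subpath $\omega$ of $\gamma$ containing the marked anchor. The starts of $\omega$ and $\eta'$ are within $L$, except possibly when $\gamma,\eta$ have different starts and $\omega$ is an initial part of $\gamma$. The symmetric statement holds for the ends.

*Proof.* Take the last vertex of $\alpha$ that is within $L$ of a lattice point of $\eta$. Delete the parts of the two paths before these two points. If there is no such vertex, delete nothing.

The deleted part of $\alpha$ is a geodesic with the same start as $\eta$, or is left-optimal. Moving the endpoint by $L$ changes the relevant optimal score by at most $C_1L$. So the deleted part of $\eta$ scores at most $C_1L$ more than the deleted part of $\alpha$.

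Do the same after the first vertex of $\alpha'$ within $L$ of $\eta$. The two cuts of $\eta$ occur in the correct order, because $L<R$. They cost at most $2\Delta$. The remaining paths have the required properties. ∎

## 6. The renewal expansion

Consider alignments
$$\gamma=\beta_0\,\mathsf a\,\beta_1\cdots\mathsf a\,\beta_k,\qquad\beta_i\in\mathcal H.\tag{13}$$
Every geodesic has a unique such form. Let $\chi^\circ,\chi^-,\chi^+,\chi^\pm$ be the indicators that $\gamma$ is a geodesic, left-optimal, right-optimal, or a peak.

Removing a set $\mathcal B$ of the $k$ anchors splits $\gamma$ into blocks. Given a superscript $\bullet$, the first block inherits its left condition, if any, and the last block inherits its right condition, if any. Blocks inheriting no condition have superscript $\circ$. With this convention, define
$$\pi^\bullet(\gamma)=\sum_{\mathcal B}(-1)^{|\mathcal B|}\prod_{\text{blocks}}\chi .$$
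Möbius inversion gives
$$\chi^\bullet(\gamma)=\sum_{\mathcal B}\prod_{\text{blocks}}\pi.\tag{14}$$

Call $\gamma$ *covered* if each of its anchors is the marked anchor of a subpath that is an inner witness, an initial left witness, or a final right witness. We claim that
$$|\pi^\bullet(\gamma)|\le2^k\,\mathbf 1\{\gamma\text{ is covered}\}.\tag{15}$$

Fix an anchor. If $\chi(\alpha\,\mathsf a\,\alpha')=\chi(\alpha)\chi(\alpha')$ for every possible block containing it, then the terms defining $\pi^\bullet$ cancel in pairs. Otherwise, since the conditions pass to subpaths, some block has $\chi(\alpha)=\chi(\alpha')=1$ but $\chi(\alpha\,\mathsf a\,\alpha')=0$. Let $\eta$ be the geodesic, left-optimal or right-optimal path that beats this block. It cannot contain the anchor, since uniqueness would then force it to equal the block. By Lemma 4 it avoids the anchor, and Lemma 7 supplies the witness. This proves (15).

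For real $\theta$, put
$$w_\theta(\gamma)=w(\gamma)e^{\theta|\gamma|},\qquad H_\theta=\sum_{\mathcal H}w_\theta,\qquad A_\theta=w_\theta(\mathsf a)H_\theta .$$

**Lemma 8.** For large $R$, if $\theta\le\kappa/2$ and $A_\theta\le2$, then
$$\sum_{\gamma:\,k\ge1}4^kw_\theta(\gamma)\,\mathbb P_\gamma(\gamma\text{ is covered})\le\frac{3H_\theta}R,$$
where the sum is over alignments (13).

*Proof.* Choose a minimal family of the witnesses whose union contains all anchors, and order it from left to right. By minimality, the odd-numbered members are disjoint, and so are the even-numbered ones. One of these two subfamilies contains $k_1\ge k/2$ anchors. Keep it, and call the other anchors *lone*. Then
$$4^k\le R^{-(k-k_1)}(16R)^{k_1}.$$

We may therefore assign a factor $1/R$ to each lone anchor and a factor $e^{\kappa|\omega|/2}$ to each retained witness $\omega$, since $\omega$ has at most $|\omega|/(2R)$ anchors. By (12) and $|\omega|\ge2R$, the total expected weight of the witnesses of each kind, with this factor included, is at most $\min(1,w_\theta(\mathsf a))e^{-\kappa R}$.

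Apart from an optional witness at each end, $\gamma$ consists of members of $\mathcal H$ separated by lone anchors or inner witnesses. The events at the two ends depend on independent letters. The sum is thus at most
$$H_\theta\left(\frac{(1+e^{-\kappa R})^2}{1-A_\theta(R^{-1}+e^{-\kappa R})}-1\right)\le\frac{3H_\theta}{R}.\qquad∎$$

**Lemma 9.** For large $R$, $A_0=1+O(1/R)$, and $A_{\theta_0}\le2$ for some $\theta_0=\theta_0(R)\in(0,\kappa/2)$.

*Proof.* For $\theta<0$, the sum $G_\theta=\sum_{\mathcal G}w_\theta$ is finite by (3). If $A_\theta\le2$, then (15) and Lemma 8 show that $\Pi_\theta=\sum_\gamma w_\theta(\gamma)\pi^\circ(\gamma)$ converges absolutely, with $|\Pi_\theta-H_\theta|\le3H_\theta/R$. By (14),
$$G_\theta\big(1-w_\theta(\mathsf a)\Pi_\theta\big)=\Pi_\theta>0.\tag{16}$$
Hence $A_\theta\le2$ implies $A_\theta<1+6/R$.

On $(-\infty,0)$ the function $A_\theta$ is continuous, and it tends to $0$ at $-\infty$. So $A_\theta<1+6/R$ throughout, and monotone convergence gives $A_0\le1+6/R$. Lemma 5 now provides $\theta_0$. It also gives $G_\theta\to\infty$ as $\theta\uparrow0$. Then (16) forces $w(\mathsf a)\Pi_0=1$, and thus $A_0\ge1-6/R$. ∎

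### Generating functions

For an alignment of $(x,y)$, put $\psi=\log h(x)-\log h(y)$. For $\gamma$ as in (13), put $\varphi(\gamma)=\sum_i\psi(\beta_i)$. For $z\in\mathbb C^3$, define
$$w_z(\gamma)=w(\gamma)\exp\big(z_1S(\gamma)+z_2|\gamma|+z_3\varphi(\gamma)\big),\qquad A_z=w_z(\mathsf a)\sum_{\mathcal H}w_z,$$
$$G^\bullet(z,\zeta)=\sum_\gamma\zeta^kw_z(\gamma)\,\mathbb E_\gamma\chi^\bullet,\qquad\Pi^\bullet(z,\zeta)=\sum_\gamma\zeta^kw_z(\gamma)\,\mathbb E_\gamma\pi^\bullet .$$
The earlier subscript $\theta$ corresponds to $z=(0,\theta,0)$ and $\zeta=1$.

Both $|S|$ and $|\varphi|$ are $O(|\gamma|)$, so $|w_z|\le w_{\theta_0}$ when $|\operatorname{Re}z|$ is small. By (15) and Lemma 8, each $\Pi^\bullet$ is holomorphic for such $z$ and $|\zeta|<2$. There, the function $f=1-\zeta w_z(\mathsf a)\Pi^\circ$ satisfies
$$|f(z,\zeta)-(1-\zeta A_z)|\le12/R,\qquad f(0,1)=0.\tag{17}$$
The letters to the left and to the right of an alignment are independent. So (14) gives the following identities of power series in $\zeta$:
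$$G^\bullet=\frac{\Pi^\bullet}f\quad(\bullet=\circ,-,+),\qquad G^\pm=\Pi^\pm+\frac{\zeta w_z(\mathsf a)\Pi^-\Pi^+}f.\tag{18}$$

For $z$ near $0$, Rouché's theorem shows that $f(z,\cdot)$ has exactly one zero in $|\zeta|<3/2$. It is simple, and we write it as $e^{-r(z)}$, with $r$ analytic and $r(0)=0$.

For real $z$, this zero is a pole of $G^\circ(z,\cdot)$ and equals its radius of convergence. Hence $r$ is convex, by Hölder's inequality, and $G^\circ(z,1)<\infty$ exactly when $r(z)<0$. By (3), this sum is finite at $z=(-\epsilon,0,0)$ and at $z=(0,-\epsilon,0)$ for small $\epsilon>0$. Convexity gives
$$\partial_1r(0)>0,\qquad\partial_2r(0)>0.\tag{19}$$
In particular, $z_1\mapsto f((z_1,0,0),1)$ has a simple zero at $0$.

**Lemma 10.** For large $R$, both $\Pi^-(0,1)$ and $\Pi^+(0,1)$ are positive.

*Proof.* Among the highest-scoring paths ending at the origin, take one whose start is farthest away. Every nonempty path ending at that start has negative score. By stationarity, a given point has this last property with some probability $p_0>0$, which does not depend on $R$.

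Let $\gamma\in\mathcal G$. With probability at least $p_0$, the empty path at the start of $\mathsf a\gamma$ is left-optimal. On that event, Lemmas 4 and 7 show that either $\mathsf a\gamma$ is left-optimal or an initial part of it is a witness. By (12), for $\theta<0$,
$$G^-((0,\theta,0),1)\ge w_\theta(\mathsf a)(p_0-e^{-\kappa R})G_\theta .$$
Since $G^-/G^\circ=\Pi^-/\Pi^\circ$, letting $\theta\uparrow0$ proves the claim for $\Pi^-$. The other case is symmetric. ∎

**Lemma 11.** If $\tau\in\mathbb R$ and $f((i\tau,0,0),1)=0$, then $e^{i\tau S(x,y)}=1$ for all words $x,y$.

*Proof.* At $\zeta=1$ we have $G^\circ=(1-f)/(w_z(\mathsf a)f)$. So the hypothesis says that the continuation of $\sum_{m,n}Z_{\lambda+z_1}(m,n)$ has a pole at $i\tau$. This statement does not involve $R$, so the hypothesis holds for every large $R$.

Identify $\mathcal H$ with the pairs of words for which no optimal alignment contains a gapless match of $u$ with $u$. Give it the probability law $P_R=w/H_0$. By (17) and Lemma 9,
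$$e^{i\tau(\sigma+S)}\to1\quad\text{in }P_R\text{-probability as }R\to\infty.\tag{20}$$
Removing an initial part of an optimal alignment of a pair in $\mathcal H$ leaves a pair in $\mathcal H$. Hence, for every alignment $\alpha$,
$$P_R(\text{some optimal alignment begins with }\alpha)\le w(\alpha).\tag{21}$$

Fix $(x_0,y_0)$. Take a second word $u'$ from Lemma 3, with large fixed length $R'$ and score $\sigma'$. Put
$$T(x,y)=(x_0u'x,\ y_0u'y).$$
Suppose an optimal alignment of $T(x,y)$ avoids the displayed match of $u'$. Lemma 7, applied with the anchor $\mathsf a'$ of $u'$, gives an inner witness $\alpha\,\mathsf a'\alpha'$. Here $\alpha$ is a final part of an optimal alignment of $(x_0,y_0)$, so $w(\alpha)\ge w_0$ for some $w_0=w_0(x_0,y_0)>0$. Also, $\alpha'$ begins an optimal alignment of $(x,y)$. By (12) and (21), this event has $P_R$-probability at most $e^{-\kappa R'}/w_0$, which is at most $1/4$ for large $R'$.

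Outside that event, every optimal alignment of $T(x,y)$ uses a diagonal step of the displayed match. Then (2) gives
$$S(T(x,y))=S(x_0,y_0)+\sigma'+S(x,y).\tag{22}$$

Suppose in addition that $T(x,y)\notin\mathcal H$, so that an optimal alignment contains a gapless match of $u$. If this match lay within $x$ and $y$, then (2) would produce an optimal alignment of $(x,y)$ containing it, which is impossible. So $x$ or $y$ begins with one of $O(1)$ suffixes $v$ of $u$, each of length $R-O(1)$.

Cut the geodesic of $(x,y)$ at the first vertex where all of $v$ has been used. An overshoot of $j$ letters lies in a gap and costs $\delta j$. By (21) and Lemma 3(2), the probability of beginning with $v$ is at most
$$\mu(v)h(v)\sum_{j\ge0}e^{-\lambda\delta j}=o(1).$$

Thus, for large $R$, on a set of $P_R$-probability at least $1/2$, the map $T$ takes values in $\mathcal H$ and satisfies (22). On this set it is injective and multiplies weights by a constant independent of $R$. Applying (20) to this set and to its image gives $e^{i\tau(S(x_0,y_0)+\sigma')}=1$. The empty pair, with the same $u'$, gives $e^{i\tau\sigma'}=1$. ∎

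## 7. The tail for one pair of blocks

Fix a large $R$. For a Borel set $E$, let $\nu(E)$ be the probability that a peak with score in $E$ starts at the origin.

**Proposition 12.** There is $K>0$ such that $\nu[t,\infty)\sim Ke^{-\lambda t}$ as $t\to\infty$ in $\Gamma$.

*Proof.* For $\operatorname{Re}z_1<0$,
$$\int e^{(\lambda+z_1)t}\,\nu(dt)=G^\pm((z_1,0,0),1).$$
By (18), this function continues meromorphically across the imaginary axis. By (19) and Lemma 10, it has a simple pole at $0$, with principal part $-b/z_1$ for some $b>0$. By Lemma 11, a pole at $i\tau$ requires $\tau\Gamma\subset2\pi\mathbb Z$.

Suppose $\Gamma=d\mathbb Z$ with $d>0$. The transform is then a power series in $e^{dz_1}$ whose only singularity on the unit circle is a simple pole at $1$. Hence $e^{\lambda t}\nu(\{t\})\to bd$, and $K=bd/(1-e^{-\lambda d})$.

Suppose $\Gamma=\mathbb R$. We use the Wiener–Ikehara theorem [14]: if $U$ is nondecreasing, $\int_0^\infty e^{-\xi t}dU(t)$ converges for $\operatorname{Re}\xi>1$, and its difference from $b/(\xi-1)$ extends continuously to $\operatorname{Re}\xi\ge1$, then $U(t)\sim be^t$. Apply it to $dU=e^{(\lambda+1)t}\nu(dt)$. Integration by parts gives the claim with $K=b/\lambda$. ∎

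Call a path *long* if its length exceeds $C_4t$. By (3) at $\theta=\lambda/2$, we can choose $C_4$ so that, for each point $p$,
$$\mathbb P(\text{a long path of nonnegative score starts or ends at }p)=O(e^{-2\lambda t}).\tag{23}$$
By $Z_\lambda\le1$ and Markov's inequality,
$$\mathbb P(\text{a path of score}\ge t\text{ that is not long starts at }p)=O(t^2e^{-\lambda t}).\tag{24}$$

**Proposition 13.** As $t\to\infty$ in $\Gamma$, uniformly for $t^4\le m,n\le3t^4$,
$$\mathbb P(M_{m,n}\ge t)\sim Kmn\,e^{-\lambda t}.$$

*Proof.* Let $V$ count the peaks in the rectangle with score at least $t$. Proposition 12 and (23) give $\mathbb EV\sim Kmn\,e^{-\lambda t}$.

Suppose $M_{m,n}\ge t$. A best path in the rectangle is then a peak, unless it comes within $C_4t$ of the boundary or a long path of nonnegative score starts or ends in the rectangle. By (23) and (24),
$$0\le\mathbb P(M_{m,n}\ge t)-\mathbb P(V\ge1)=O\big(t^3(m+n)e^{-\lambda t}\big)=o(\mathbb EV).$$

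Next, $V-\mathbf 1\{V\ge1\}$ is at most the number of counted peaks $\gamma$ for which another peak $\eta$ in the rectangle has $S(\eta)\ge S(\gamma)$. These two peaks share no vertex. By Lemma 4, $\eta$ avoids every anchor of $\gamma$. By Lemma 7, either $\gamma$ is covered, or $\gamma$ itself, with some anchor marked, has a rival in the rectangle. (A path without anchors is trivially covered.)

We have $\mu(\gamma)\le e^{-\lambda t}w(\gamma)$ and $|\gamma|\ge t/s_+$. Use Lemma 8 at $\theta_0$, together with $H_{\theta_0}<\infty$, in the first case, and Lemma 6 in the second. This gives
$$\mathbb EV-\mathbb P(V\ge1)\le t^{O(1)}e^{-\lambda t-\theta_0t/s_+}=o(\mathbb EV).\qquad∎$$

## 8. Anti-clustering and the proof of Theorem 1

Exceedances could cluster if one block aligned well with many others. The function $h$ controls this possibility.

**Lemma 14.** Call a pair $(x,y)$ of total length $N$ *exceptional* if
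$$\log h(x)>\tfrac12\lambda S(x,y)-\tfrac14c_0N .$$
For some $c_3>0$, the total weight $\sum\mu(x)\mu(y)e^{\lambda S(x,y)}$ of the exceptional pairs of length $N$ is $O(e^{-c_3N})$.

*Proof.* An exceptional pair satisfies at least one of
$$\lambda S-\log h(x)-\log h(y)\le c_0N,\qquad\psi>c_0N/2 .$$

*First alternative.* Fix the two lengths. Let $W$ be the weight of the pairs satisfying it, and $Q$ the normalized weight on them. Mutual information is at most the relative entropy with respect to any product law. Choose the product law with factors proportional to $\mu(x)h(x)$ and $\mu(y)h(y)$. By (4),
$$I_Q\le c_0N-\log W+O(\log N).$$
Proposition 2 gives $\log W=\lambda\mathbb E_QS-D(Q)\le\frac12I_Q-c_0N+C$. Hence $\log W\le-c_0N/3+O(\log N)$.

*Second alternative.* Put
$$P(\theta)=\limsup_N\frac1N\log\sum_{\gamma\in\mathcal G,\ |\gamma|=N}w(\gamma)e^{\theta\psi(\gamma)} .$$
This function does not depend on $R$, and it is even by symmetry. For any large $R$, (5) gives
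$$|\psi(\gamma)-\varphi(\gamma)|\le C\sum_i\log(2R+|\beta_i|)\le C'\,\frac{\log R}R\,(|\gamma|+2R),$$
with $C'$ independent of $R$.

By (19), there is an analytic function $g$ near $0$ with $g(0)=0$ and $r(0,-g(\theta),\theta)=0$. The sum $G^\circ((0,-g',\theta),1)$ is finite for $g'$ slightly larger than $g(\theta)$. Therefore $P(\theta)\le g(\theta)+C'|\theta|\log R/R$. Averaging over $\pm\theta$ gives
$$P(\theta)\le O_R(\theta^2)+C'|\theta|\log R/R .$$
Choose $R$ large and then $\theta>0$ small, so that $P(\theta)<c_0\theta/2$. The exponential Markov inequality finishes the proof. ∎

Call a word $x$ *heavy* if $h(x)\ge e^{(\lambda/2-2\varepsilon)t}$.

**Lemma 15.** If $\varepsilon>0$ is small enough, then uniformly for $m,n\le3t^4$,
$$\mathbb P(M_{m,n}\ge t,\ X_1^m\text{ has a heavy factor})=o(e^{-\lambda t}).$$

*Proof.* Since $\mathbb P(M_{m,n}>(1+\varepsilon)t)\le t^{O(1)}e^{-\lambda(1+\varepsilon)t}$, we may assume $M_{m,n}\le(1+\varepsilon)t$.

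Take a path of score at least $t$ and a heavy factor. Write the factor as $x_-x_0x_+$, where $x_0$ is the possibly empty part used by the path. Cut the path into three parts, the middle one aligning $x_0$ with some $y_0$. The three global scores sum to at least $t-2\Delta$.

There are $t^{O(1)}$ choices of all the positions involved. For each choice, the three pairs of words and the words $x_-,x_+$ are independent. We apply Markov's inequality to the exponential of $\lambda$ times the sum of the three scores.

By (3) and (4), the case $\max(h(x_-),h(x_+))\ge e^{\varepsilon t}$ contributes at most $t^{O(1)}e^{-(\lambda+\varepsilon)t}$.

In the remaining case, (4) gives $\log h(x_0)\ge(\lambda/2-5\varepsilon)t$ for large $t$. For $\varepsilon<\lambda/20$, this implies $|x_0|\ge c_4t$, with $c_4>0$ independent of $\varepsilon$. Also $S(x_0,y_0)\le(1+\varepsilon)t$. If $(5+\lambda/2)\varepsilon<c_0c_4/4$, the pair $(x_0,y_0)$ is therefore exceptional. By Lemma 14, this case contributes at most $t^{O(1)}e^{-(\lambda+c_3c_4)t}$. ∎

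We use the Chen–Stein bound in the following form [1, Theorem 1]. Let $W=\sum_\alpha\xi_\alpha$ be a finite sum of indicators. Suppose each $\xi_\alpha$ is independent of the family of indicators outside a neighbourhood $\mathcal N_\alpha\ni\alpha$. Then
$$|\mathbb P(W=0)-e^{-\mathbb EW}|\le(b_1+b_2)\,\frac{1-e^{-\mathbb EW}}{\mathbb EW},\tag{25}$$
where
$$b_1=\sum_\alpha\sum_{\beta\in\mathcal N_\alpha}\mathbb E\xi_\alpha\,\mathbb E\xi_\beta,\qquad b_2=\sum_\alpha\sum_{\beta\in\mathcal N_\alpha\setminus\{\alpha\}}\mathbb E\xi_\alpha\xi_\beta .$$

**Proof of Theorem 1.** Take $\varepsilon$ from Lemma 15, and put $\mathcal E=Kmn\,e^{-\lambda t}$. Split $X_1^m$ and $Y_1^n$ into blocks $\mathbf x_i$ and $\mathbf y_j$ with lengths in $[t^4,3t^4]$. Let $\xi_{ij}$ indicate that the local score of $(\mathbf x_i,\mathbf y_j)$ is at least $t$ and that neither block has a heavy factor. Put $W=\sum\xi_{ij}$. Proposition 13 and Lemma 15 give $\mathbb EW\sim\mathcal E$.

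The neighbourhood of $(i,j)$ consists of the pairs sharing a block with it. If $\mathbf x_i$ has no heavy factor, sum over its factors and over starting positions in $\mathbf y_{j'}$. The definition of $h$ gives
$$\mathbb E[\xi_{ij'}\mid\mathbf x_i]\le t^{O(1)}e^{-\lambda t}e^{(\lambda/2-2\varepsilon)t}.$$
If $\mathbf x_i$ has a heavy factor, the left side is zero. For $j'\ne j$, the indicators $\xi_{ij}$ and $\xi_{ij'}$ are independent given $\mathbf x_i$. The same statements hold with the sequences exchanged. Since $m,n\le e^{(\lambda/2+\varepsilon)t}$,
$$b_1+b_2\le\mathbb EW\,(m+n)\,t^{O(1)}e^{-(\lambda/2+2\varepsilon)t}=o(\mathbb EW).$$
By (25),
$$\mathbb P(W\ge1)\sim1-e^{-\mathcal E}.$$

Clearly $W\ge1$ implies $M_{m,n}\ge t$. Conversely, if $M_{m,n}\ge t$ and $W=0$, some path of score at least $t$ falls into one of three cases.

- It is long. By (23), this has probability $O(mn\,e^{-2\lambda t})$.
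- It is not long and crosses a block boundary. There are $O(mn/t^3)$ possible starts, so by (24) this has probability $O(\mathcal E/t)$.
- It lies in a pair of blocks, one of which has a heavy factor. By Lemma 15, this has probability $o(\mathcal E)$.

Hence
$$(1+o(1))(1-e^{-\mathcal E})\le\mathbb P(M_{m,n}\ge t)\le(1+o(1))(1-e^{-\mathcal E})+o(\mathcal E).$$
This proves the theorem along any sequence on which $\mathcal E$ is bounded. Along a sequence with $\mathcal E\to\infty$, the lower bound tends to $1$ and suffices. Passing to subsequences gives the stated uniformity. ∎
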